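\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Local Dirichlet Forms on Sierpi\'nski Carpets Without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Preface}

We study diffusions on planar Sierpi\'nski carpets whose holes are placed without any symmetry. There are three results.
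\begin{enumerate}
\item[(1)] A criterion for existence. For an explicit class of such carpets, a diffusion with sub-Gaussian heat kernel exists if and only if $\rho\tau<1$. Here $\rho$ is the growth rate of the resistances, and $\tau$ is the largest proportion of parallel lines that miss the holes.
\item[(2)] A complete answer for one rectangular hole. Remove an $a\times b$ block, $a\ge b$, from anywhere in the interior of an $L\times L$ square. The carpet carries such a diffusion if and only if $a(2L-b)<L^2$.
\item[(3)] Existence whenever few squares are removed, wherever they lie.
\end{enumerate}

\section{Introduction and Main Results}

\subsection{Motivation and History}

Cut the unit square into $L^2$ equal squares, delete some that do not touch the boundary, and repeat the same pattern in each remaining square. Let $K$ be the limit set, $\alpha$ its Hausdorff dimension and $\nu$ its normalized Hausdorff measure. We say that $K$ \emph{carries a Brownian motion} (BM) if some strongly local regular Dirichlet form on $L^2(K;\nu)$ has a heat kernel with
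\begin{equation}\label{hk}
p_t(x,y)\asymp\frac{C}{t^{\alpha/\beta}}\exp\Big(-c\Big(\frac{|x-y|^\beta}{t}\Big)^{\frac1{\beta-1}}\Big),\qquad x,y\in K,\ 0<t<1,
\end{equation}
for some $\beta>1$. The constants in the upper and lower bounds may differ.

\subsubsection*{Construction on Symmetric Carpets}

Barlow and Bass \cite{BB89,BB90,BB99} constructed BM when the pattern has all the symmetries of the square, and Kusuoka and Zhou \cite{KZ} gave a second construction. Grigor'yan and Yang \cite{GY,Yang} found an analytic one. They deduce from resistance estimates that the rescaled graph energies are weakly monotone, and then obtain the local form from a limit of non-local forms.

The class of examples has since grown. Cao and Qiu \cite{CQ} allow the cells to leave the grid but keep the symmetries of the square; see also \cite{CQW}. Kigami \cite{Kig23} treats some square-based sets with no global symmetry, in which neighbouring cells are mirror images of each other. Murugan \cite{Mur} recently gave an analytic construction on all Barlow--Bass carpets in all dimensions.

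Each of these works uses reflections to compare resistances in different directions. To our knowledge, it has been open whether BM exists on any of the carpets described above when the pattern has no symmetry, for instance on those in Figure \ref{fig}.

\subsubsection*{Non-Existence and Anisotropy}

For finitely ramified fractals, existence can fail \cite{HHW}, and Sabot \cite{Sab} gave criteria that compare cut and shorted networks. Cao and Qiu \cite{CQ2} found a carpet-like set, with cells of unequal sizes, that has no standard self-similar energy. On the standard carpet an anisotropy of the initial conductances dies out \cite{BHHW,CCQ}. In our setting the anisotropy comes from the pattern, so it is renewed at every scale.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.5]
\fill[gray!50] (0,0) rectangle (5,5); \draw (0,0) grid (5,5);
\draw[fill=white] (1,1) rectangle (3,2);
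\fill[gray!50] (8,0) rectangle (13,5); \draw (8,0) grid (13,5);
\draw[fill=white] (9,1) rectangle (12,2);
\end{tikzpicture}
\caption{The left carpet carries a BM and the right one does not.}\label{fig}
\end{figure}

\subsection{Goals of the Paper}

We want to decide which carpets carry a BM without assuming symmetry. We use the scheme of \cite{GY,Yang}: resistance estimates, weak monotonicity, good functions, and a limit of non-local forms. The new work lies in the first step.

Bourdon and Kleiner \cite{BK} compare moduli of curve families by copying one short curve with reflections. We copy it with \emph{translations}. We show that a curve in the carpet is either almost straight, or its translates by a fine lattice form a network that crosses a cell in both directions. Almost straight curves lie near Cantor sets of lines, and their contribution can be computed.

\subsection{Basic Notions}

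Fix an integer $L\ge3$ and let $Q=[0,1]^2$. A \emph{grid square} of level $n$ is a set $L^{-n}(Q+z)$ with $z\in\Z^2$. A \emph{pattern} consists of $J\ge1$ pairwise disjoint closed topological disks in $(0,1)^2$, each a union of grid squares of level $1$. Their interiors $O_1,\dots,O_J$ are the \emph{holes}. Let $a_j/L$ and $b_j/L$ be the width and height of $O_j$.

Put $f_s(x)=(x+s)/L$. Let $S$ be the set of $s\in\{0,\dots,L-1\}^2$ for which $f_s(Q)$ meets no hole, and let $N=\#S$. The carpet $K$ is the attractor of $\{f_s\}_{s\in S}$, and $\alpha=\log N/\log L<2$. For $w\in W_n=S^n$ write $|w|=n$ and
$$f_w=f_{w_1}\circ\dots\circ f_{w_n},\qquad Q_w=f_w(Q),\qquad K_w=f_w(K).$$
The squares $Q_w$ and their integer translates are the \emph{cells} of level $n$. Let $G_n$ be the plane graph formed by the corners and sides of the $Q_w$, $w\in W_n$, and let $V_n$ be its vertex set. The periodic versions of these objects are
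$$\bK=K+\Z^2,\qquad \bG_n=G_n+\Z^2,\qquad \bO=(O_1\cup\dots\cup O_J)+\Z^2.$$

A row or column of the pattern is \emph{full} if it meets no hole. Let $\omega_h$ be the largest number of consecutive full rows, and $\omega_v$ that of consecutive full columns. The pattern is \emph{admissible} if both of the following hold.
\begin{itemize}
\item[(Ah)] $\sum_jb_j<\omega_h(L-J-1)$, or $\bO$ is invariant under $x_2\mapsto1-x_2$.
\item[(Av)] $\sum_ja_j<\omega_v(L-J-1)$, or $\bO$ is invariant under $x_1\mapsto1-x_1$.
\end{itemize}
One hole of any shape with $a_1,b_1\le L-3$ is admissible. So is every pattern with fewer than $(L-1)/2$ squares removed. Every pattern becomes admissible if we keep its holes and replace $L$ by a large multiple.

For a weight $g\ge0$ on the edges of $G_n$, and a function $u$ on $V_n$, put
$$\|g\|^2=\sum_{w\in W_n}\ \sum_{e\text{ side of }Q_w}g(e)^2,\qquad D_n(u)=\|\,|\nabla u|\,\|^2,$$
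where $|\nabla u|(e)$ is the absolute difference of $u$ along $e$. Define the conductances
\begin{align*}
h_n&=\min\{D_n(u):u(1,t)-u(0,t)=1\text{ for all }t\},\\
\bar h_n&=\min\{D_n(u):u(0,t)=0,\ u(1,t)=1,\ u(t,0)=u(t,1)\text{ for all }t\}.
\end{align*}
Define $v_n$ and $\bar v_n$ by exchanging the coordinates, and set
$$m_n=\min(h_n,v_n),\qquad M_n=\max(\bar h_n,\bar v_n),\qquad \rho=\lim_{n\to\infty}m_n^{-1/n}.$$
Clearly $m_n\le M_n$. The limit exists and exceeds $1$ by Corollary \ref{cor_rho}.

Let $q\in\Z^2$ be primitive. A digit $d\in\{0,\dots,L-1\}$ is \emph{clear} for $q$ if the strip $\{x:d<L\,q\cdot x<d+1\}$ misses $\bO$, and \emph{blocked} otherwise. Let $\tau(q)$ be the proportion of clear digits. It vanishes when $|q_1|+|q_2|\ge L$. The \emph{transparency} of the pattern is
$$\tau=\max_q\tau(q).$$
The numbers $\tau_h=\tau((0,1))$ and $\tau_v=\tau((1,0))$ are the proportions of full rows and of full columns. We have $2/L\le\tau_h,\tau_v\le\tau\le1-1/L$.

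\subsection{Statement of the Main Results}

\begin{thm}\label{thm_main}
For an admissible pattern the following are equivalent.
\begin{enumerate}
\item[(1)] $K$ carries a BM.
\item[(2)] $M_n\asymp m_n$ for all $n\ge0$.
\item[(3)] $\rho\tau<1$.
\end{enumerate}
In this case the exponent in \eqref{hk} is $\beta^*=\log(N\rho)/\log L$, and the Dirichlet form can be chosen so that
\begin{equation}\label{form}
\begin{gathered}
\calF=\Big\{u\in C(K):\sup_n\rho^nD_n(u)<\infty\Big\},\\
\calE(u)\asymp\sup_n\rho^nD_n(u),\qquad \calE(u)=\rho\sum_{s\in S}\calE(u\circ f_s).
\end{gathered}
\end{equation}
\end{thm}

The value of $\rho$ is unknown even for the standard carpet. Condition (3) can nevertheless be decided in many cases.

\begin{thm}\label{thm_rect}
Suppose that the pattern has one hole, a rectangle with sides $a/L$ and $b/L$, where $1\le b\le a\le L-2$. Whatever its position, $K$ carries a BM if and only if
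$$a(2L-b)<L^2.$$
In particular, $K$ carries a BM whenever the hole is a square.
\end{thm}

\begin{thm}\label{thm_few}
There is an absolute constant $c_0>0$ such that $K$ carries a BM in each of the following cases.
\begin{enumerate}
\item[(a)] $\sum_jr_j^3\le c_0L$, where $r_j$ is the number of squares that make up $O_j$.
\item[(b)] The pattern is admissible and $\tau_h=\tau_v=\tau$.
\end{enumerate}
\end{thm}

\begin{rmk}
We make no claim about patterns that are not admissible, about higher dimensions, or about uniqueness of the self-similar form.
\end{rmk}

\subsection{Structure of the Paper}

Section \ref{sec_pre} contains quoted results and estimates valid for every pattern. Section \ref{sec_curves} studies translates of curves, and Section \ref{sec_res} deduces the resistance estimates. The form is constructed in Section \ref{sec_con}. The three theorems are proved in Sections \ref{sec_p1}--\ref{sec_p3}.

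NOTATION. Positive constants $c,C$, and those implicit in $\asymp$, $\lesssim$ and $\gtrsim$, may depend on the pattern but not on levels or functions. For a quadratic form we write $\calE(u)=\calE(u,u)$. The \emph{faces} of a closed subset of $\R^2$ are the components of its complement.

\section{Preliminary}\label{sec_pre}

\subsection{Some Results on the Carpet}

The holes do not touch $\partial Q$. Hence $\partial Q_w\subseteq K_w$, $\bK\cap Q=K$, and
\begin{equation}\label{periodic}
\bK=\{x:L^kx\notin\bO\text{ for all }k\ge0\},\qquad \bG_{n+1}=L^{-1}\bG_n\setminus\bO.
\end{equation}
In particular $L\bK\subseteq\bK$ and $L\bG_{n+1}\subseteq\bG_n\subseteq\bK$.

Call two cells of the same level \emph{adjacent} if they share a side. Since the closed holes are disjoint disks, the cells $Q_s$, $s\in S$, are connected under adjacency. So are the cells of level $n$ that contain a given vertex, in the plane or in either strip $\R\times[0,1]$, $[0,1]\times\R$. Two points of $K$ at distance less than $L^{-n}$ lie in cells of level $n$ with a common vertex. It follows that $K$ is quasiconvex. Also $\nu(B(x,r))\asymp r^\alpha$ for $x\in K$ and $r\le1$. The following two known results therefore apply.

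\begin{prop}[{\cite[Theorems 15.10 and 15.11]{Kig12}; see also \cite{Kum}}]\label{prop_hk}
Let $(\calE,\calF)$ be a strongly local regular Dirichlet form on $L^2(K;\nu)$ with $1\in\calF\subseteq C(K)$, and let $\beta>\alpha$. If
$$\sup\{(u(x)-u(y))^2:u\in\calF,\ \calE(u)\le1\}\asymp|x-y|^{\beta-\alpha}\quad\text{for all }x,y\in K,$$
then \eqref{hk} holds.
\end{prop}

\begin{prop}[{\cite{GHL03,GHL15}; see also \cite[Theorem 4.5]{KM}}]\label{prop_conv}
Let a strongly local regular Dirichlet form $(\calE,\calF)$ on $L^2(K;\nu)$ satisfy \eqref{hk}, and let $\mu_u$ denote the energy measure of $u$. Then $\beta\ge2$. For every ball $B=B(x,r)$ with $r\le1$,
$$\int_B(u-u_B)^2\,d\nu\le Cr^\beta\mu_u(B(x,Cr))\quad\text{for all }u\in\calF,$$
where $u_B$ is the mean of $u$ on $B$. Moreover, some $\chi\in\calF$ with $0\le\chi\le1$ and $\calE(\chi)\le Cr^{\alpha-\beta}$ equals $1$ on $B$ and $0$ off $B(x,2r)$.
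\end{prop}

\subsection{Some Auxiliary Results}

Let $u$ be a function on vertices of level $n+k$, and $P$ a finite union of cells of level $k$. We write $D(u;P)$ for the sum of $|\nabla u|^2$ over the sides of all cells of level $n+k$ in $P$. Thus $D(u;Q_w)=D_n(u\circ f_w)$. The \emph{variation} of $u$ on a path is the sum of $|\nabla u|$ over its edges.

\begin{lem}\label{lem_cross}
Let $P$ consist of $\ell$ consecutive cells of level $k$ in a row. Then some path of $\bG_{n+k}$ in $P$ joins the left and right sides of $P$ and has variation at most $(\ell D(u;P)/h_n)^{1/2}$. The same holds for columns, with $v_n$.
\end{lem}

\begin{proof}
Let $d(x)$ be the least variation on a path in $P$ from the left side to $x$. Let $\delta$ be the minimum of $d$ on the right side; we may assume $\delta>0$. Restrict $\min(1,d/\delta)$ to each of the $\ell$ cells, rescale the restrictions to $V_n$, and add them. The sum is a competitor for $h_n$ with energy at most $\ell D(u;P)/\delta^2$.
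\end{proof}

Let $R_n$ be the least constant such that $(\osc_{V_n}u)^2\le R_nD_n(u)$ for all $u$.

\begin{lem}\label{lem_super}
For all $n,k\ge0$ we have $m_{n+k}\ge c\,m_nm_k$ and $R_n^{1/2}\le C\sum_{j=0}^nm_j^{-1/2}$.
\end{lem}

\begin{proof}
Let $u$ be given on vertices of level $n+k$. In each cell $P$ of level $k$, choose a horizontal and a vertical crossing as in Lemma \ref{lem_cross}, by a rule that depends only on the increments of $u$ in $P$. Let $u[P]$ be the value of $u$ where the horizontal crossing first meets the vertical one.

If $P,P'$ are horizontally adjacent, a horizontal crossing of $P\cup P'$ meets the vertical crossings of both cells. Vertical adjacency is similar. Hence
\begin{equation}\label{adj}
(u[P]-u[P'])^2\le 8D(u;P\cup P')/m_n\qquad\text{for adjacent }P,P'.
\end{equation}

Take for $u$ the minimizer for $h_{n+k}$, extended to $\R\times[0,1]$ by $u(x_1+1,x_2)=u(x)+1$. For a vertex $z$ of level $k$, let $U(z)$ be the mean of $u[P]$ over the cells of the strip that contain $z$. Then $U$ is a competitor for $h_k$, and \eqref{adj} gives $D_k(U)\le Ch_{n+k}/m_n$. The same argument applies to $v_{n+k}$. This proves the first claim.

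Now let $u$ be a function on $V_n$, and $P\subseteq Q$ a cell of level $j<n$. The left column of children of $P$ is full. A vertical crossing of this column meets the horizontal crossing of $P$ and that of each child in the column. By Lemma \ref{lem_cross} and \eqref{adj}, every child $P'$ of $P$ satisfies
$$|u[P]-u[P']|\le C\big(m_{n-j}^{-1/2}+m_{n-j-1}^{-1/2}\big)D_n(u)^{1/2}.$$
Summing over nested cells that shrink to a given vertex proves the second claim.
\end{proof}

\begin{lem}\label{lem_ext}
Every function $U$ on $V_k$ has an extension $u$ to $V_{n+k}$ with $D_{n+k}(u)\le CM_nD_k(U)$. The extension is constant on each cell on whose corners $U$ is constant. Moreover $m_{n+k}\le CM_nm_k$.
\end{lem}

\begin{proof}
Let $\phi,\psi$ be the minimizers for $\bar h_n,\bar v_n$. They take values in $[0,1]$. For $w\in W_k$, let $p_w$ be the bilinear polynomial that agrees with $U\circ f_w$ at the corners of $Q$, and put $u\circ f_w=p_w(\phi,\psi)$. The boundary conditions on $\phi$ and $\psi$ make these definitions agree on common sides. They also show that a competitor for $h_k$ or $v_k$ extends to one for $h_{n+k}$ or $v_{n+k}$. The energy bound holds because $p_w$ is $CD_0(U\circ f_w)^{1/2}$-Lipschitz on $Q$.
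\end{proof}

\begin{cor}\label{cor_rho}
The limit $\rho$ exists, $L^2/N\le\rho<\infty$, and $m_n\lesssim\rho^{-n}\lesssim M_n$.
\end{cor}

\begin{proof}
The coordinate functions give $M_n\le2(N/L^2)^n$. The positive sequence $cm_n$ is supermultiplicative, so Fekete's lemma gives the limit and $cm_n\le\rho^{-n}$. Finally $m_{jn}\le(CM_n)^jm_0$ for all $j$, so $\rho^{-n}\le CM_n$.
\end{proof}

The next lemma is the usual cutting bound with a remainder term.

\begin{lem}\label{lem_cut}
We have $h_{n+1}\ge\tau_hh_n+(2L^2R_n)^{-1}$. If $m_n\gtrsim\sigma^n$ for some $\sigma\in(0,1)$, then
\begin{equation}\label{cut}
h_{n+1}\ge\tau_hh_n+c\,\sigma^n.
\end{equation}
The same statements hold for $v_n$ and $\tau_v$.
\end{lem}

\begin{proof}
Let $u$ be the minimizer for $h_{n+1}$. In a full row, let $u_0,\dots,u_{L-1}$ be the functions $u\circ f_s$ from left to right, and let $\bar u$ be their mean. Then $L\bar u$ is a competitor for $h_n$, so
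$$\sum_jD_n(u_j)=LD_n(\bar u)+\sum_jD_n(u_j-\bar u)\ge h_n/L+D_n(u_0-\bar u).$$
Choose a full row next to a row that is not full. Let $d$ be the increment of $u$ along the common side of their leftmost cells. The corresponding increment of $\bar u$ is $1/L$. So $D_n(u_0-\bar u)\ge(d-1/L)^2/R_n$, and the leftmost cell of the other row has energy at least $d^2/R_n$. Adding up the $\tau_hL$ full rows and this cell gives the first claim. If $m_n\gtrsim\sigma^n$, then $R_n\lesssim\sigma^{-n}$ by Lemma \ref{lem_super}.
\end{proof}

\section{Translates of Curves}\label{sec_curves}

We first show that the translates of a curve that is not straight have bounded faces. Sums of non-parallel continua are known to have interior points \cite{BJJ}. We need a uniform version, which holds because $\alpha<2$.

\begin{lem}\label{lem_wide}
For all $\Lambda\ge1$ and $\varepsilon>0$ there are $k_0$ and $\Delta_0$ with the following property. Let $\gamma\subseteq\bK$ be a curve of diameter at most $\Lambda$ that does not lie within distance $\varepsilon$ of a line. Then every face of $\gamma+L^{-k_0}\Z^2$ has diameter at most $\Delta_0$.
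\end{lem}

\begin{proof}
There are points $x$, $x+\xi$, $x+\eta$ of $\gamma$ with $|\det(\xi,\eta)|\ge\varepsilon^2$. Take paths $\gamma_1,\gamma_2:[0,1]\to\gamma$ from $x$ to $x+\xi$ and from $x$ to $x+\eta$. Extend them to $\R$ by $\gamma_1(s+1)=\gamma_1(s)+\xi$ and $\gamma_2(t+1)=\gamma_2(t)+\eta$. The map $F(s,t)=\gamma_1(s)-\gamma_2(t)$ sends the lines $s\in\Z$ and $t\in\Z$ into
$$Y=\big((\gamma-x)\cup(x-\gamma)\big)+\Z\xi+\Z\eta.$$
As $\gamma\subseteq\bK$, its $r$-neighbourhood has area at most $C\Lambda^2r^{2-\alpha}$ for $r\le1$. Choose $r$ so that this bound is less than $\varepsilon^2/2$. Then the $r$-neighbourhood of $Y$ does not cover a fundamental domain of $\Z\xi+\Z\eta$. So some disk $B(y,r)$ misses $Y$.

The map $F$ is at bounded distance from the invertible linear map $(s,t)\mapsto s\xi-t\eta$. Hence the image of the boundary of a large integer square has winding number $\pm1$ about $y$. By additivity, the image of the boundary of some unit integer square has nonzero winding number about $y$, and so about every point of $B(y,r)$. The image of this square therefore contains $B(y,r)$. It is a translate of $F([0,1]^2)\subseteq\gamma-\gamma$.

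Thus $\gamma-\gamma$ contains a disk of radius $r$. If $L^{-k_0}<r/10$, it contains two linearly independent vectors $z_1,z_2\in L^{-k_0}\Z^2$. The set $\gamma+\Z z_i$ contains a periodic curve that stays within distance $\Lambda$ of a line parallel to $z_i$. The lattice translates of this curve confine each face of $\gamma+L^{-k_0}\Z^2$ to a strip of width $4\Lambda+1$ parallel to $z_i$. The angle between $z_1$ and $z_2$ is bounded away from $0$ and $\pi$, since $|z_i|\le\Lambda$ and $|\det(z_1,z_2)|\ge L^{-2k_0}$.
\end{proof}

Segments in a carpet have only finitely many directions; see \cite{DT} for the standard carpets. The next lemma uses an approximate form of this fact.

\begin{lem}\label{lem_dich}
There are constants $k_0,\Delta$ and a finite set $\mathcal Q$ of primitive vectors such that every curve $\gamma\subseteq\bK$ satisfies at least one of the following.\begin{enumerate}
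\item[(a)] Every face of $L^{k_0}\gamma+\Z^2$ has diameter at most $\Delta$.
\item[(b)] $\osc_{x\in\gamma}q\cdot x\le\Delta$ for some $q\in\mathcal Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a disk $B(x_0,2\delta)$ inside a hole, and put $Y=B(x_0,\delta)+\Z^2$. Let $\varphi$ be a smooth periodic function of mean $1$ supported in $Y$. If a segment $[y,y+\xi]$ misses $Y$, integrating the Fourier series of $\varphi$ along it gives
$$1\le\sum_{q\ne0}|\hat\varphi(q)|\min(1,|q\cdot\xi|^{-1}).$$
The coefficients are summable. So there is a constant $A\ge1$ such that every such segment admits a primitive $q$ with
\begin{equation}\label{kron}
|q|\le A,\qquad|q\cdot\xi|\le A.
\end{equation}
Let $\mathcal Q$ be the set of primitive vectors with $|q|\le A$. Put $\varepsilon=\delta/2$, and take $\Lambda$ large in terms of $A$ and $\delta$. Let $k_0,\Delta_0$ be given by Lemma \ref{lem_wide} for $4\Lambda$ and $\varepsilon$, and put $\Delta=\max(L^{k_0}\Delta_0,2\Lambda)$.

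If $\diam\gamma\le2\Lambda$, then (b) holds with $q=(1,0)$. Otherwise cut $\gamma$ into consecutive arcs with diameters in $[\Lambda,2\Lambda]$. Call the union of two consecutive arcs a \emph{piece}. If some piece does not lie within $\varepsilon$ of a line, Lemma \ref{lem_wide} gives (a).

Suppose that every piece lies within $\varepsilon$ of a line. Its projection to that line is a segment $I$ of length at least $\Lambda-1$. This segment misses $Y$, so \eqref{kron} provides a vector $q\in\mathcal Q$. The oscillation of $q\cdot x$ on the piece is at most $2A$. For large $\Lambda$, an arc of diameter at least $\Lambda$ has this property for at most one pair $\pm q\in\mathcal Q$. Consecutive pieces share an arc, so one $q$ serves for all of them.

We claim that $q\cdot(x-x_0)\notin\Z$ for all $x\in\gamma$. Otherwise the line through $x$ orthogonal to $q$ contains points of $x_0+\Z^2$ at spacing $|q|\le A$. Take a piece containing $x$. Its segment $I$ passes within $\varepsilon$ of $x$, and makes with this line an angle whose sine is at most $A/(\Lambda-1)$. So $I$ passes within $\varepsilon+2A^2/(\Lambda-1)<\delta$ of $x_0+\Z^2$, a contradiction.

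Since $\gamma$ is connected, the claim gives $\osc_\gamma q\cdot x\le1$.
\end{proof}

Translates of a curve by a fine lattice may enter the holes. We now show that enough remains after these parts are deleted. This is the only place where admissibility is used.

\begin{lem}\label{lem_net}
Let the pattern be admissible. There is $k_1\ge1$ with the following property. Let $n\ge k_1$, and let $\gamma$ be a path in $\bG_n$ such that the faces of $L^k\gamma+\Z^2$ have diameter at most $\Delta$ for $0\le k\le k_1$. If $u$ is a minimizer for $h_n$ or for $v_n$, then
$$\sum_e|\nabla u|(e)\ge1,$$
where the sum is over the edges of $G_n$ contained in $\gamma+L^{-k_1}\Z^2$.
\end{lem}

\begin{proof}
We treat $h_n$ using (Ah); the case of $v_n$ uses (Av) in the same way. For $0\le k\le k_1$ put
$$\Gamma_k=(L^k\gamma+L^{k-k_1}\Z^2)\cap\bG_{n-k}.$$
This is a $\Z^2$-periodic subgraph that contains $L^k\gamma+\Z^2$. So its faces have diameter at most $\Delta$. By \eqref{periodic}, $\Gamma_k=L^{-1}\Gamma_{k+1}\setminus\bO$ for $k<k_1$.

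We use planar duality in the following form. If all faces of $\Gamma_k$ have height less than that of a closed axis-parallel rectangle, then $\Gamma_k$ joins the left and right sides within the rectangle.

First suppose that $\sum_jb_j<\omega_h(L-J-1)$. Let $t_k$ be the supremum of the heights of the faces of $\Gamma_k$. A face $F$ of $\Gamma_k$ is a union of faces of $L^{-1}\Gamma_{k+1}$ and integer translates of holes. It contains at most one translate of each $O_j$. Otherwise $F+z=F$ for some $z\ne0$, and $F$ would be unbounded.

Join two points of $F$ by a shortest chain of these open sets in which consecutive members intersect. Faces and holes alternate in the chain, so it contains at most $J+1$ faces. Therefore
$$Lt_k\le\sum_jb_j+(J+1)t_{k+1}.$$
Since $t_{k_1}\le\Delta$, for sufficiently large $k_1$ we obtain
$$t_1\le\frac{\sum_jb_j}{L-J-1}+\Big(\frac{J+1}L\Big)^{k_1-1}\Delta<\omega_h.$$
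So $L^{-1}\Gamma_1$ crosses arbitrarily long rectangles in the band formed by $\omega_h$ consecutive full rows. This band misses $\bO$. Hence $\Gamma_0$ contains paths of arbitrarily large horizontal extent in $X=\R\times[0,1]$.

Next suppose that $\bO$ is invariant under $x_2\mapsto1-x_2$, and put $X=\R^2$. Then $\Gamma_0$ has such paths in $X$, because its faces have bounded diameter. The minimizer is unique up to a constant, so it is symmetric, and $u(t,0)=u(t,1)$.

In both cases $u$ extends to the vertices in $X$ by $u(x+z)=u(x)+z_1$, where $z$ runs over the integer translations that preserve $X$. The quotient of $\Gamma_0\cap X$ by these translations is a finite graph. It has a closed walk with nonzero horizontal displacement, and hence a simple cycle with nonzero horizontal displacement. Along a lift of this cycle $u$ changes by a nonzero integer. The edges of the cycle are represented by distinct edges of $\Gamma_0\cap Q$, which proves the lemma.
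\end{proof}

\section{Resistance Estimates}\label{sec_res}

The aim of this section is the following inequality. It says that any conductance much larger than $m_n$ is carried by straight lines.

\begin{thm}\label{thm_key}
Let the pattern be admissible. For all $i\ge1$ and $n\ge k_0+k_1$,
$$M_{n+i}\le C\tau^iM_n+CL^{2i}m_n.$$
\end{thm}

\begin{cor}\label{cor_res}
If the pattern is admissible and $\rho\tau<1$, then $M_n\asymp m_n$.
\end{cor}

\begin{proof}
Put $x_n=M_n/m_n$. Theorem \ref{thm_key} and Lemma \ref{lem_super} give
$$x_{n+i}\le\frac{C\tau^i}{m_i}\,x_n+\frac{CL^{2i}}{m_i}.$$
Since $m_i^{1/i}\to1/\rho>\tau$, we can fix $i$ so that the coefficient of $x_n$ is at most $1/2$. Then $x_n$ is bounded.
\end{proof}

To prove the theorem we count the places where straight curves can lie. For $q\in\mathcal Q$ and $s\in\Z$, call the strip $\{x:|L^iq\cdot x-s|\le\Delta+1\}$ \emph{passable} if it contains a curve of $\bK$ of diameter at least $1$. Let $\Sigma_i$ be the union of all passable strips. It is $\Z^2$-periodic.

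\begin{lem}\label{lem_count}
The set $\Sigma_i$ meets at most $C\tau^iL^{2i}$ of the cells $Q_w$, $w\in W_i$.
\end{lem}

\begin{proof}
Fix $q\in\mathcal Q$ and a blocked digit $d$. Under $x\mapsto q\cdot x$, an open grid square of level $1$ maps onto an open interval with endpoints in $L^{-1}\Z$. So the image of some open grid square in $\bO$ contains $(d/L,(d+1)/L)$.

Let $I$ be a closed interval that lies in $(d/L,(d+1)/L)$ modulo $1$. Integer translates of that square cut the strip $\{q\cdot x\in I\}$ at spacing $|q|$. Hence every curve of $\bK$ in this strip has diameter less than $L^{j_1}$, for a constant $j_1$.

Now let $0\le s<L^i$ give a passable strip, and write $s=\sum_{j=0}^{i-1}d_jL^{i-1-j}$ in base $L$. Suppose that $j\ge j_1$ and $d_j$ is blocked. Then $s$ lies within $\Delta+1$ of a multiple of $L^{i-1-j}$. Otherwise, multiplying the curve by $L^j$ would contradict the previous paragraph.

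Classify the values of $s$ by their first blocked digit $d_j$ with $j\ge j_1$, if there is one. As $\tau L\ge2$, their number is at most
$$C(\tau L)^i+C\sum_{j<i}(\tau L)^j\le C(\tau L)^i.$$
Passability has period $L^i$ in $s$, and only strips with $|s|\le CL^i$ meet $Q$. Each of them meets at most $CL^i$ cells of level $i$ in $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_key}]
We bound $\bar h_{n+i}$; the bound for $\bar v_{n+i}$ is proved in the same way. Call a path in $\bG_{n+i}$ from $\{x_1=0\}$ to $\{x_1=1\}$ a \emph{traversal}.

Suppose that $g$ is a $\Z^2$-periodic weight for which every traversal has $g$-length at least $1$. The $g$-distance from $\{x_1=0\}$, truncated at $1$, is then a competitor for $\bar h_{n+i}$. So $\bar h_{n+i}\le\|g\|^2$. We construct such a weight as $g=g_1+g_2$.

Call a traversal $\gamma$ \emph{straight} if $\osc_\gamma q\cdot x\le\Delta L^{-i}$ for some $q\in\mathcal Q$. A straight traversal lies in $\Sigma_i$. Let $\phi$ be the minimizer for $\bar h_n$, extended to $\bG_n$ by $\phi(x+z)=\phi(x)+z_1$. Put
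$$g_1(e)=L^{-i}|\nabla\phi|(L^ie)\ \text{ if }e\subseteq\Sigma_i,\qquad g_1(e)=0\ \text{ otherwise}.$$
Along $L^i\gamma$ the function $\phi$ changes from $0$ to $L^i$. So every straight traversal has $g_1$-length at least $1$. By Lemma \ref{lem_count}, $\|g_1\|^2\le C\tau^iM_n$.

Next put $n'=n-k_0$, and let $u$ be a minimizer for the smaller of $h_{n'}$ and $v_{n'}$. Define
$$g_2(e)=\sum_{e'}|\nabla u|(e'),$$
where $e'$ runs over the edges of $G_{n'}$ that are translates of $L^{i+k_0}e$ by vectors of $L^{-k_1}\Z^2$. This weight is periodic. Each sum has at most $C$ terms, and each $e'$ occurs for at most $CL^{2i}$ edges $e$ of $G_{n+i}$. Together with Lemma \ref{lem_super}, this gives
$$\|g_2\|^2\le CL^{2i}m_{n'}\le CL^{2i}m_n.$$

Let $\gamma$ be a traversal that is not straight. For every $j\ge i$, the curve $L^j\gamma\subseteq\bK$ violates alternative (b) of Lemma \ref{lem_dich}, so it satisfies (a). Hence Lemma \ref{lem_net} applies to the path $L^{i+k_0}\gamma$ in $\bG_{n'}$. It shows that $\gamma$ has $g_2$-length at least $1$.
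\end{proof}

\section{Weak Monotonicity Result and Good Functions}\label{sec_con}

This section follows the scheme of \cite{GY,Yang}. The idea of averaging over scales to gain self-similarity goes back to \cite{KZ}.

\begin{thm}\label{thm_con}
If $M_n\asymp m_n$, there is a strongly local regular Dirichlet form on $L^2(K;\nu)$ that satisfies \eqref{form}, and \eqref{hk} with $\beta=\beta^*$.
\end{thm}

\begin{proof}
By Corollary \ref{cor_rho} and Lemma \ref{lem_super}, $M_n\asymp m_n\asymp\rho^{-n}$ and $R_n\lesssim\rho^n$. Put $\calE_n=\rho^nD_n$, and note that $\rho=L^{\beta^*-\alpha}$.

\emph{Weak monotonicity.} Applying the bound on $R_k$ in every cell of level $n$ gives
\begin{equation}\label{wm}
\calE_n(u)\le C\calE_{n+k}(u)\qquad\text{for all }n,k\ge0.
\end{equation}
Applying the resistance bound in two intersecting cells of size comparable to $|x-y|$ gives
\begin{equation}\label{holder}
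(u(x)-u(y))^2\le C|x-y|^{\beta^*-\alpha}\calE_n(u)\qquad\text{for all }x,y\in V_n.
\end{equation}
Define $\calF$ as in \eqref{form}.

\emph{Good functions.} Let $x\ne y$ in $K$. Choose the least $k$ with $L^{-k}\le|x-y|/10$, and let $U$ be the indicator in $V_k$ of the corners of a cell containing $x$. Lemma \ref{lem_ext} gives extensions $u_n$ to $V_{n+k}$ with $\calE_{n+k}(u_n)\le C\rho^k$.

By \eqref{holder}, a subsequence converges on $\bigcup_nV_n$ to a function that extends to some $u\in C(K)$. We have $u(x)=1$ and $u(y)=0$. By \eqref{wm},
\begin{equation}\label{good}
\sup_n\calE_n(u)\le C|x-y|^{\alpha-\beta^*}.
\end{equation}
Thus the algebra $\calF$ separates points. It contains the constants, so it is dense in $C(K)$.

\emph{The limit.} For $\beta<\beta^*$ put $\lambda=L^{\beta-\beta^*}$, and consider the renormalized non-local form
$$E_\beta(u)=(1-\lambda)\sum_{n=0}^\infty L^{(\beta-\alpha)n}D_n(u)=(1-\lambda)\sum_{n=0}^\infty\lambda^n\calE_n(u).$$
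Fix $\beta_j\uparrow\beta^*$. For $u\in\calF$, let $\calE(u)$ be the limit of $E_{\beta_j}(u)$ along a fixed free ultrafilter. Then $\calE$ is a Markovian quadratic form, and \eqref{wm} gives
$$c\sup_n\calE_n(u)\le\liminf_n\calE_n(u)\le\calE(u)\le\sup_n\calE_n(u).$$

By \eqref{holder}, a Cauchy sequence for $\calE+\|\cdot\|_{L^2}^2$ converges uniformly. Since $\sup_n\calE_n$ is lower semicontinuous under uniform convergence, $(\calE,\calF)$ is closed. It is regular because $\calF$ is a dense subspace of $C(K)$. It is strongly local because $\calE_n(u,u')=0$ for large $n$ whenever $u'$ is constant near the support of $u$.

Self-similarity follows from $\calE_{n+1}(u)=\rho\sum_s\calE_n(u\circ f_s)$, since shifting a bounded sequence changes its Abel mean by $O(1-\lambda)$. Finally, \eqref{holder}, \eqref{good} and Proposition \ref{prop_hk} give \eqref{hk}.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_p1}

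Corollary \ref{cor_res} gives (3)$\Rightarrow$(2). Theorem \ref{thm_con} gives (2)$\Rightarrow$(1) and \eqref{form}. Two implications remain.

\begin{proof}[Proof of (1)$\Rightarrow$(2)]
Let $(\calE,\calF)$ satisfy \eqref{hk}, and put $\sigma=L^{\alpha-\beta}$. By Proposition \ref{prop_conv}, $\beta\ge2>\alpha$, so $\sigma<1$. Summing the Poincar\'e inequality over shrinking balls shows that every $u\in\calF$ has a continuous version with
\begin{equation}\label{morrey}
(\osc_{B(x,r)}u)^2\le Cr^{\beta-\alpha}\mu_u(B(x,Cr)).
\end{equation}
In particular $D_n(u)\le C\sigma^n\calE(u)$.

We first bound $m_n$ from below. The cutoff functions of Proposition \ref{prop_conv} yield a partition of unity $\{\chi_z\}_{z\in V_n}$, with $\chi_z$ supported in $B(z,CL^{-n})$ and $\calE(\chi_z)\le C\sigma^{-n}$. Given $U$ on $V_n$, put $u=\sum_zU(z)\chi_z$.

Vertices at distance at most $CL^{-n}$ are joined in $G_n$ by a bounded number of edges. So $(u-U)^2\le CD_n(U)$ on $V_n$, and strong locality gives $\calE(u)\le C\sigma^{-n}D_n(U)$. By \eqref{morrey}, $R_n\lesssim\sigma^{-n}$. Hence $m_n\ge1/R_n\gtrsim\sigma^n$.

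We next bound $M_n$ from above. The four grid squares of level $2$ with corner $x_0=(L^{-1},L^{-2})$ are cells. By regularity there is a nonnegative $u\in\calF$ such that $\chi(x)=u(x_0+L^{-2}x)$, defined on $\bK\cap[-1,1]^2$, equals $1$ on $\bK\cap[-\frac12,\frac12]^2$ and vanishes on the boundary of $[-1,1]^2$. Extend $\chi$ by zero, and put
$$\phi(x)=\frac{\sum_{z\in\Z^2}z_1\chi(x-z)}{\sum_{z\in\Z^2}\chi(x-z)},\qquad x\in K.$$
The denominator is at least $1$, and only four values of $z$ contribute. So $D_n(\phi)\le CD_{n+2}(u)\le C\sigma^n$. The function $\phi$ is a competitor for every $\bar h_n$. The same construction with $z_2$ bounds $\bar v_n$.

Thus $M_n\lesssim\sigma^n\lesssim m_n$. This also shows that $\rho=1/\sigma$, that is, $\beta=\beta^*$.
\end{proof}

\begin{proof}[Proof of (2)$\Rightarrow$(3)]
By Corollary \ref{cor_rho}, $h_n\asymp v_n\asymp\rho^{-n}$. By \eqref{cut}, the bounded sequence $y_n=\rho^nh_n$ satisfies $y_{n+1}\ge\rho\tau_hy_n+c$. Hence $\rho\tau_h<1$, and likewise $\rho\tau_v<1$.

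It remains to treat the case $\tau=\tau(q)$ with $q_1q_2\ne0$. We use the form of Theorem \ref{thm_con}. Let $T$ be the set of sums $\sum_{j\ge1}d_jL^{-j}$ with all digits clear for $q$. As $2\le\tau L<L$, it is a Cantor set. For $t\in T+\Z$, the line $\ell_t=\{x:q\cdot x=t\}$ lies in $\bK$ by \eqref{periodic}.

Choose $t_*\in T+\Z$ such that $\ell_{t_*}$ meets the interior of $Q$. Choose $u\in\calF$ whose values at the two ends of the chord $\ell_{t_*}\cap Q$ differ by $2$. For $t$ near $t_*$, the values at the ends of $\ell_t\cap Q$ differ by at least $1$. Put $e_w=\rho^{|w|}\calE(u\circ f_w)$. By \eqref{holder},
\begin{equation}\label{ew}
(\osc_{K_w}u)^2\le C\rho^{-|w|}e_w.
\end{equation}
By self-similarity, $\sum e_w\le\calE(u)$ for any family of cells with disjoint interiors.

Fix a bounded gap of $T$, of length $\delta$. For each large $j$, the set $T+\Z$ has at least $c(\tau L)^j$ gaps of length $\delta L^{-j}$ near $t_*$. Let $(t,t')$ be one of them. Fix $j_0$ with $(|q_1|+|q_2|)L^{-j_0}<\delta$. The chord $\ell_t\cap Q$ passes through the interiors of at most $CL^j$ grid squares $P$ of level $j+j_0$. Each is a cell, since the chord lies in $K$.

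The points where the chord enters and leaves $P$ are the ends of the arc $\partial P\cap\{q\cdot x>t\}$. Cover this arc by the maximal cells that lie in $P\cap\{q\cdot x>t\}$ and touch $\partial P$. The parent of such a cell meets both $\ell_t$ and $\partial P$. As $\ell_t$ is not parallel to an axis, there are at most $C$ such cells of each level.

Let $\mathcal W$ be the family of all these cells, for all $P$. They have disjoint interiors and lie in the strip $\{t<q\cdot x<t'\}$. By continuity of $u$, \eqref{ew} and the Cauchy--Schwarz inequality,
$$1\le\Big(\sum_{w\in\mathcal W}\osc_{K_w}u\Big)^2\le C\sum_{w\in\mathcal W}\rho^{-|w|}\sum_{w\in\mathcal W}e_w\le CL^j\rho^{-j}\sum_{w\in\mathcal W}e_w.$$
Different gaps give disjoint strips. Summing over the gaps and over all large $j$ gives $\calE(u)\ge c\sum_j(\rho\tau)^j$. Hence $\rho\tau<1$.
\end{proof}

\section{Proof of Theorem \ref{thm_rect}}\label{sec_p2}

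We may assume that the hole has width $a/L$ and height $b/L$. If $b\le L-3$, the inequality in (Ah) holds. If $b=L-2$, the pattern is invariant under $x_2\mapsto1-x_2$. The same applies to (Av), so the pattern is admissible.

A primitive vector $q$ has $\min(L,|q_1|a+|q_2|b)$ blocked digits. Hence $\tau=\tau_h=1-b/L$. Put
$$\kappa=\frac{L-b}L+\frac b{L-a}.$$
A direct computation shows that $\kappa\tau<1$ if and only if $a(2L-b)<L^2$. By Theorem \ref{thm_main}, it remains to prove that $\rho\tau<1$ if and only if $\kappa\tau<1$.

For $0\le y<L^k$, let $X(y)$ be the set of columns occupied by the cells of level $k$ in row $y$ of $Q$. Its size is a product over the $k$ digits of $y$. The factor is $L-a$ when the digit is a row of the hole, and $L$ otherwise. Therefore
\begin{equation}\label{kappa}
\sum_{y=0}^{L^k-1}\frac1{\#X(y)}=\kappa^k.
\end{equation}
Minimizing over functions of $x_2$ alone gives $v_k\le2\kappa^{-k}$. So $\rho\ge\kappa$, and $\rho\tau<1$ implies $\kappa\tau<1$.

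For the converse we show that a large horizontal conductance acts as a short circuit. The same mechanism is used on the standard carpet in \cite{BHHW}.

\begin{lem}\label{lem_short}
For all $n\ge0$ and $k\ge1$,
$$\frac1{v_{n+k}}\le\frac{16\kappa^k}{v_n}+\frac{8L^{3k}}{h_n}.$$
\end{lem}

\begin{proof}
Let $u$ be a minimizer for $v_{n+k}$, extended by $u(x_1,x_2+1)=u(x)+1$. Row $L^k$ is a translate of row $0$. Put $\eta=(L^kv_{n+k}/h_n)^{1/2}$.

By Lemma \ref{lem_cross}, each maximal horizontal run of cells of level $k$ in $Q$ has a horizontal crossing of variation at most $\eta$. For the cells $(x,y)$ of the run, let $U(x,y)$ be the value of $u$ at the start of this crossing. In row $L^k$ use the translated crossing, so that $U(x,L^k)=U(x,0)+1$.

Put $X'(y)=X(y)\cap X(y+1)$. For $x\in X'(y)$, let $P_{x,y}$ be the union of the cells $(x,y)$ and $(x,y+1)$. A vertical crossing of $P_{x,y}$ meets the chosen crossings in both rows. Hence
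\begin{equation}\label{vert}
|U(x,y+1)-U(x,y)|\le2\eta+\big(2D(u;P_{x,y})/v_n\big)^{1/2}.
\end{equation}

Let $\bar U(y)$ be the mean of $U(\cdot,y)$ over $X(y)$. We claim that both $\bar U(y)$ and $\bar U(y+1)$ can be computed as means over $X'(y)$. This is clear if $X(y)=X(y+1)$, which includes the case $y=L^k-1$.

Otherwise let $j$ be the first position at which the digits of $y$ and $y+1$ differ. Their later digits are $L-1$ and $0$ respectively, and these are full rows. So one of $X(y)$, $X(y+1)$ contains the other. The larger set is a union of complete blocks of columns, each block having its first $j-1$ digits fixed. The smaller set takes the fraction $1-a/L$ of each block. In the row of the larger set, $U$ is constant on each block. This proves the claim.

By \eqref{kappa}, $\sum_y1/\#X'(y)\le2\kappa^k$. Also $\sum_{x,y}D(u;P_{x,y})\le2v_{n+k}$. Average \eqref{vert} over $X'(y)$, sum over $y$, and apply the Cauchy--Schwarz inequality. We obtain
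$$1=\bar U(L^k)-\bar U(0)\le2L^k\eta+(8\kappa^kv_{n+k}/v_n)^{1/2}.$$
Squaring gives the lemma.
\end{proof}

Assume that $\kappa\tau<1$, and fix $k$ with $16(\kappa\tau)^k\le1/2$. By Lemma \ref{lem_short}, the sequence $z_n=\tau^n/v_n$ satisfies
\begin{equation}\label{z}
z_{n+k}\le\tfrac12z_n+C\tau^n/h_n.
\end{equation}
Lemma \ref{lem_cut} gives $h_n\gtrsim\tau^n$. So $z_n$ is bounded, and $m_n\gtrsim\tau^n$. Now \eqref{cut} with $\sigma=\tau$ gives $h_n\gtrsim n\tau^n$, and then \eqref{z} gives $z_n\to0$. Thus $m_n/\tau^n\to\infty$. Since $m_n\lesssim\rho^{-n}$, we conclude that $\rho\tau<1$. \qed

\section{Proof of Theorem \ref{thm_few}}\label{sec_p3}

We begin with (b). Lemma \ref{lem_cut} gives $m_n\gtrsim\tau^n$. Then \eqref{cut} and its vertical version give $m_n\gtrsim n\tau^n$. Since $m_n\lesssim\rho^{-n}$, we have $\rho\tau<1$, and Theorem \ref{thm_main} applies.

We turn to (a). In this part all constants are absolute. If $c_0\le1/4$, fewer than $(L-1)/2$ squares are removed, so the pattern is admissible. We bound $\rho$ by constructing a flow.

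Choose a point $x_j\in O_j$ for each $j$. At a corner $z\in Q$ of a grid square of level $1$, put $\Phi(z)=x_j$ if $z\in\overline{O_j}$, and $\Phi(z)=z$ if $z$ lies in no closed hole. Extend $\Phi$ bilinearly to each grid square. Then $\Phi:Q\to Q$ is the identity on $\partial Q$ and is constant on each hole.

Let $\lambda_s$ be the Lipschitz constant of $\Phi$ on $Q_s$. It equals $1$ if $Q_s$ touches no closed hole. Otherwise it is at most $Cr_j$ for one of the holes that $Q_s$ touches. At most $8r_j$ cells touch $\overline{O_j}$. Hence
$$\theta:=L^{-2}\sum_{s\in S}\lambda_s^2\le1+CL^{-2}\sum_jr_j^3.$$

Let $\Phi_0$ be the identity. Define $\Phi_{n+1}=\Phi\circ f_s\circ\Phi_n\circ f_s^{-1}$ on $Q_s$, and $\Phi_{n+1}=\Phi$ on the holes. By induction, $\Phi_n$ is continuous, is the identity on $\partial Q$, and is constant on each $f_w(O_j)$ with $|w|<n$. Moreover
$$\sum_{w\in W_n}(\diam\Phi_n(Q_w))^2\le2\theta^n.$$

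Identify the left and right sides of $Q$, and regard $G_n$ as a graph on the cylinder $(\R/\Z)\times\R$. Its bounded faces are the interiors of the cells of level $n$ and the sets $f_w(O_j)$ with $|w|<n$. Give each of them the value of the second coordinate of $\Phi_n$ at one of its points. Give the lower and upper unbounded faces the values $0$ and $1$.

On each oriented edge, let $I(e)$ be the value on its left minus the value on its right. Then $I$ is a divergence-free flow with unit flux around the cylinder. By continuity of $\Phi_n$, $|I(e)|$ is at most the sum of $\diam\Phi_n(Q_w)$ over the cells that contain $e$. So $\sum_eI(e)^2\le C\theta^n$.

Let $u$ be a competitor for $h_n$. Summation by parts gives $\sum_eI(e)\,du(e)=1$, where $du$ is the signed increment and each edge is counted once. By the Cauchy--Schwarz inequality, $h_n\ge c\theta^{-n}$. The same bound holds for $v_n$. So $\rho\le\theta\le1+1/L$ if $c_0$ is small enough. Since $\tau\le1-1/L$, we have $\rho\tau<1$, and Theorem \ref{thm_main} applies. \qed

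\end{document}
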